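\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\gtemp}{\pi_1^{\mathrm{temp}}}
\newcommand{\F}{\mathbf F}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\KK}{\mathbf K}
\newcommand{\G}{\mathbb G}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\title{Tempered anabelian geometry of hyperbolic curves\\ in equal characteristic}
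\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

\subsection*{The problem}

Let $K$ be an algebraically closed field, complete for a nontrivial
nonarchimedean absolute value, and let $X$ be a hyperbolic curve over $K$.
Andr\'e's \emph{tempered fundamental group} \cite{And} is the prodiscrete group
\[\Pi=\gtemp(X)=\varprojlim_Y\Gal(Y^\infty/X),\]
where $Y$ runs through the finite \'etale Galois covers of $X$ and $Y^\infty$
is the universal topological cover of the Berkovich space of $Y$. When $K$ has
characteristic $p>0$, we only allow covers $Y$ that are tamely ramified at the
cusps. This is no restriction if $X$ is proper.

No Galois action is given, and yet $\Pi$ retains much of the geometry of $X$.
Mochizuki recovered from it the graph of the stable reduction \cite{Moc}; see
Gaulhiac \cite{Gau} for general ground fields. The main anabelian theorem of
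Lepage's thesis (\cite[th.~3.4.6]{Lep}, published in \cite{Lep10}) recovers the
lengths of the edges as well, for Mumford curves defined over a discretely
valued field of mixed characteristic. The thesis asks whether the lengths can be
recovered for every curve, and whether $\Pi$ determines $X$ itself.

Subsequent work has concerned mixed characteristic. Lepage showed that $\Pi$
determines the topological space underlying the Berkovich space when $X$
satisfies resolution of nonsingularities \cite{Lep13,Lep23}, and Mochizuki and
Tsujimura proved this property for all hyperbolic curves over $\overline\Q_p$
\cite{MT}. The curve itself was recovered, up to Galois conjugation, for
once-punctured Tate curves \cite{Lep13} and for curves of genus $0$ \cite{Tsu}
over $\overline\Q_p$. In characteristic $p$, the closest results concern the
profinite tame fundamental group of curves over $\overline\F_p$. Tamagawa showed
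that it determines a hyperbolic curve in genus $0$ \cite{Tam03}, and determines
it up to finitely many possibilities in general \cite{Tam04}.

\subsection*{Contents of the paper}

We answer both of Lepage's questions in characteristic $p$, for every curve
whose tempered fundamental group is not profinite.

\medskip
\emph{Let $X/K$ and $X'/K'$ be hyperbolic curves in characteristic $p>0$, and
let $\phi:\Pi\to\Pi'$ be an isomorphism between their tempered fundamental
groups. Suppose that $\Pi$ is not compact. Then, after raising the absolute
value of $K'$ to a suitable power, $\phi$ is induced by an isomorphism
$X_\KK\simeq X'_\KK$ over a common valued extension $\KK$ of $K$ and $K'$}
(theorem~\ref{main}).
\medskip

In particular the metric graphs of the two stable reductions are homothetic.
There is no condition on $p$, on the type of the curve, on the components of the
reduction or on the field of definition. The group $\Pi$ is noncompact as soon
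as $X$, or one of its tame covers, has bad reduction. The rescaling and the
extension cannot be avoided, since neither changes $\Pi$. Over local fields the
statement becomes:

\medskip
\emph{Every isomorphism between the geometric tempered fundamental groups of two
non-isotrivial hyperbolic curves over $\overline{\F_p((t))}$ comes from an
isomorphism of schemes} (corollary~\ref{local}).
\medskip

One step of the proof also works in mixed characteristic. There it strengthens
the conclusion of \cite[th.~3.4.6]{Lep} and removes the hypothesis of a discrete
valuation:

\medskip
\emph{Over arbitrary ground fields of mixed characteristic $(0,p)$, two proper
hyperbolic Mumford curves with isomorphic tempered fundamental groups become
isomorphic over a common valued extension} (theorem~\ref{mixed}).
\medskip

The Kummer torsors of order $p^h$ used in \cite{Lep} are not \'etale in
characteristic $p$. We replace them by Artin--Schreier covers of very large
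conductor, which we construct on tame covers. Such a cover is described, to high
precision, by an exact differential form, and $\phi$ preserves the norms of
these forms. Adding translates of one form allows us to measure any polynomial
in certain periods of the curve. This identifies the fields generated by the
periods of $X$ and of $X'$, and the periods determine the curve.

Several ingredients come from elsewhere. We take from Lepage the use of large
topological covers to localize a torsor \cite{Lep}, and the principle that the
zeros of a form create new components in stable reductions \cite{Lep13}. Our
vanishing statements rest on Raynaud's theta divisor and his count of torsion
points \cite{Ray}, and on Tamagawa's ramified version \cite{Tam03}, where the
effect of base $p$ digits on $p$-ranks is also exploited. We use the different
function of Cohen, Temkin and Trushin \cite{CTT}. The approximation of Frobenius
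by a norm is borrowed from the field of norms of Fontaine and Wintenberger
\cite{Win}.

\subsection*{Questions left aside}

\begin{itemize}
\item If $\Pi$ is compact, it is the profinite tame fundamental group of the
reduction of $X$, which is smooth. We prove nothing about this case.
\item In mixed characteristic we only treat Mumford curves. Our argument for
general curves needs covers of degree $p$ of unbounded conductor, which exist
only in characteristic $p$.
\end{itemize}

\subsection*{Plan}

Section~1 contains preliminaries. Section~2 studies exact forms on the universal
topological cover, and section~3 constructs the classes of large conductor. We
recover the metric in section~4, a set of $K$-points in section~5 and the curve
in section~6. Section~7 deals with mixed characteristic.

\section{Preliminaries}

In sections 1 to 6, $K$ and $K'$ have characteristic $p$, and
$\phi:\Pi\to\Pi'$ is an isomorphism of topological groups, with $\Pi$
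noncompact. A prime denotes the object that corresponds under $\phi$.

\subsection{Covers and their skeleta}\label{covers}

A path in a graph is \emph{reduced} if it never backtracks, and a \emph{leaf} is
a vertex of valence $1$. We use two standard facts about a finite connected
graph $\G$.
\begin{itemize}
\item[(G1)] If $\G$ has no leaf and has a vertex of valence at least $3$, any
two oriented edges are the first and last edges of a reduced path. By inserting
a closed path, we can make its length equal to any large number, up to a bounded
error.
\item[(G2)] A finite connected graph immersed in $\G$ embeds in a finite
connected cover of $\G$ (M.~Hall; see \cite{Sta}).
\end{itemize}

We identify curves with their Berkovich spaces. A \emph{skeleton} of a smooth
proper curve $Y$ is the dual graph of a semistable model, embedded in $Y$. The
annulus $\{a<|z|<1\}$ has length $-\log a$. If $Y$ has genus at least $2$, we
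write $\G(Y)$ for the stable skeleton, $\Omega(Y)$ for the universal topological
cover, $\T(Y)\subset\Omega(Y)$ for the tree above $\G(Y)$, and $\Gamma(Y)$ for
the deck group. If $Z\to Y$ is \'etale and Galois with group $H$, then $\G(Z)/H$
is a skeleton of $Y$ with preimage $\G(Z)$, and the projection multiplies the
length of an edge by the order of its stabilizer. No edge is inverted, because
an automorphism exchanging the ends of an annulus fixes a $K$-point.

By a \emph{cover} we mean the compactification $Y$ of a connected tame cover of
$X$, such that $g(Y)\ge2$ and $\Gamma(Y)\neq1$. Covers are cofinal because $\Pi$
is not compact. Let $\Pi_Y\subset\Pi$ be the corresponding subgroup.

\begin{prop}\label{graphs}
For every cover $Y$, $\phi$ induces an isomorphism $\gtemp(Y)\simeq\gtemp(Y')$
and an isomorphism of trees $\T(Y)\simeq\T(Y')$. The latter is equivariant under
the normalizer of $\Pi_Y$ and preserves the genera of the vertices. If $Z\to Y$
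is \'etale and Galois with group $H$, the isomorphism $\G(Z)/H\simeq\G(Z')/H$
extends $\G(Y)\simeq\G(Y')$.
\end{prop}

\begin{proof}
An isomorphism of profinite tame fundamental groups of hyperbolic curves in
characteristic $p$ preserves the inertia groups of the cusps
\cite[th.~5.2]{Tam03}. The kernel of $\Pi_Y\to\Gamma(Y)$ is the smallest open
normal subgroup with torsion-free quotient \cite[III.2.1.9]{And}. These two
facts, applied to all covers, give the first isomorphism, and an isomorphism
between the $(p')$-tempered quotients.

In such a quotient, the decomposition groups of the vertices of $\T(Y)$ are the
maximal compact subgroups, and those of the edges are their nontrivial pairwise
intersections (\cite[th.~3.7]{Moc}, \cite{Gau}). The group of a vertex is the
prime-to-$p$ fundamental group of its residue curve minus the nodes, so together
with the valence it gives the genus. As in \cite[lem.~3.1.3]{Lep}, a vertex of
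$\G(Z)$ lies above a vertex $v$ of $\G(Y)$ if and only if the image of its group
is a noncommutative subgroup of a decomposition group of $v$. This proves the
last assertion on vertices. For edges, pass to a topological cover of $Y$ whose
graph has no loops or multiple edges.
\end{proof}

A character of $\gtemp(Y)$ of order prime to $p$ is \emph{unramified} if it is
trivial on the groups of the edges. It then comes from an \'etale cover of the
stable model, and it can be prescribed independently on the residue curves of
the vertices.

Call a cover \emph{large} if all its vertices have valence at least $4$ and have
non-hyperelliptic residue curves of genus at least $2$. Every cover has a
characteristic \'etale cover that is large. Indeed, the groups of the vertices
inject into the prime-to-$p$ fundamental group, so we can first make all the
genera at least $2$. We then take the maximal unramified abelian cover of
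exponent $\ell$, for a prime $\ell\geq5$ other than $p$. A hyperelliptic curve
has no automorphism of order $\ell$ without fixed points, so the result is
large.

\subsection{Exact forms}

Let $S$ be a skeleton of a cover $Y$, or its preimage in $\Omega(Y)$. We allow a
locally finite family of rays leading to $K$-points to be added to $S$. A
function, form or cohomology class \emph{on} a subset $\Delta\subset S$ is one
that is defined, without poles, on the set of points retracting to a
neighbourhood of $\Delta$.

Forms carry the K\"ahler seminorm \cite[\S2]{CTT}. On the skeleton of an
annulus, $|f\,dz/z|=|f|$. Let $y$ be of type~2, with residue curve $C_y$. If $t$
reduces to a separating function on $C_y$, then $|f\,dt|_y=|f|_y$. A form
$\omega\neq0$ has a reduction $\tilde\omega$ on $C_y$, defined up to a scalar.
The branches $b$ at $y$ are the closed points of $C_y$, and the outgoing slope
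of $\log|\omega|$ along $b$ is $-m_b$, where $m_b=1+\ord_b\tilde\omega$. For a
function $g$ on $\{y\}$,
\begin{equation}\label{dist}
|dg|_y=\min_h|g-h^p|_y ,
\end{equation}
and the reduction of an exact form is exact. This is clear at type~2 points,
since the fibre of the retraction is the generic fibre of a constant smooth
affine formal curve. At type~3 points one uses Laurent series.

Let $\chi:\gtemp(Y)\to\F_q^*$ be a character and $Y_\chi\to Y$ the cyclic cover
it defines. The \emph{conjugates} of $\chi$ are the characters
$\psi=i\circ\chi$, for the embeddings $i:\F_q\to K$. A
\emph{$\psi$-function} or \emph{$\psi$-form} is an eigenvector on $Y_\chi$ for
the character $\psi$. The $\psi$-functions form a line bundle $L_\psi$ of degree
$0$ on $Y$. Tame covers preserve the seminorm, so the above applies to
$\psi$-forms, with fractional orders.

On the annulus of an oriented edge $b$, with a coordinate $z$ decreasing along
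$b$, the $\psi$-functions are series in the $z^m$, with $m$ in a fixed class of
$\Z_{(p)}/\Z$. These classes form a current on $\G(Y)$, and every current of
order prime to $p$ arises in this way. We shall always be given a lifting to a
current $(j_b)$ with values in $p\Z_{(p)}$. We take $j=0$ if $\psi$ is
unramified, and $j_b=0$ outside $\G(Y)$. For a nonzero exact $\psi$-form, write
\[m_b=j_b+k_b .\]
Then $k_b$ is an integer prime to $p$, so $k_b\neq0$. For a form on $\{y\}$, we
have $k_b\ge1$ whenever $b$ is not a branch of $S$. Consider the following
conditions at $y$, the second for an ordered pair $(b,b')$ of distinct branches.
\begin{itemize}
\item[(A)] No nonzero exact $\psi$-form on $C_y$ has $k\geq1$ at all points.
\item[(B)] No nonzero exact $\psi$-form on $C_y$ has $k_b\ge-1$, $k_{b'}\ge2$,
and $k\ge1$ at all other points.
\end{itemize}
If (B) holds, the \emph{turn} $(b,b')$ is \emph{good}. A reduced path is good if
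all its turns are good, $b$ being the branch by which it arrives. Both
conditions hold at points of genus $0$, because $\sum(k_b-1)=-2$ there. Their
analogues hold at type~3 points, where a single monomial dominates. We say that
$\chi$ satisfies a condition if all its conjugates do.

\begin{lem}\label{generic}
Fix a residue curve $C$ of genus $g\ge1$ and finitely many of its points. Let
$\ell\ne p$ be a prime. Among the characters $\vartheta:\pi_1(C)\to\mu_\ell$,
the proportion of those for which $\psi\vartheta$ fails \textup{(A)}, or fails
\textup{(B)} for two of the given points, is $O(\ell^{-2})$, uniformly in $\psi$
and $j$.
\end{lem}

\begin{proof}
We use the following theorem of Raynaud \cite[th.~4.1.1]{Ray} and Tamagawa
\cite[th.~2.5]{Tam03}. Let $F$ be the Frobenius of $C$, let $s\in\{0,1\}$, and
let $D$ be an effective divisor of degree $s(p-1)$. Then the line bundles $M$ of
degree $-s$ for which $F_*(F^*M(D))/M$ has a nonzero section form a proper
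closed subset of $\mathrm{Pic}^{-s}(C)$.

Let $M_0$ be the sheaf of $\psi^{1/p}$-functions on $C$ of order at least
$j_b/p$ at every $b$. It has degree $0$. Condition (A) is the above vanishing
for $M=M_0$ and $D=0$. Condition (B) is the vanishing for $M=M_0(-b')$ and
$D=b+(p-2)b'$. Twisting by $\vartheta$ translates $M_0$ by a point of
$\ell$-torsion. Finally, any translate $\Theta$ of a fixed divisor contains
$O(\ell^{2g-2})$ such points. To see this, intersect $\Theta$ with
$[\ell]^{-1}E$, where $E$ is a complete intersection curve through $0$ with no
component in $[\ell]\Theta$.
\end{proof}

If the values of $\chi$ lie in $\F_{q_0}(\mu_\ell)$, with $q_0$ fixed, then
$\chi\vartheta$ has $O(\ell)$ conjugates. For large $\ell$ we can therefore
choose an unramified $\vartheta$, vertex by vertex, so that $\chi\vartheta$
satisfies (A) and (B) for the given points. This can be done on $Y$ and $Y'$
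simultaneously, and the same $\ell$ serves for all topological covers of $Y$. We
call such a twist \emph{generic}.

\subsection{Artin--Schreier classes}\label{AS}

An \emph{$\eps$-form} on $\Delta$ is a family of exact $\psi$-forms on the
members of an open covering of $\Delta$, whose differences have norm at most
$\eps$. Where its norm exceeds $\eps$, its norm, its reduction and its integers
$k_b$ are well defined. A $0$-form is a locally exact form.

An $\F_p$-class $c$ on $\Delta$ is locally given by an equation $u^p-u=f$. Its
\emph{conductor} at $y$ is
\[s_y(c)=\max(1,\inf_f|f|_y).\]
If $s_y(c)>1$, we apply \eqref{dist} repeatedly, replacing $h^p$ by $h$, and get
a representative with $|f|_y=|df|_y=s_y(c)$. At a type~2 point, the residue
extension is then purely inseparable.

Suppose that $s(c)\le\rho$ on $\Delta$, and let $\eps>\rho^{1/p}$. Two local
representatives of norm at most $\eps^p$ differ by $h^p-h$, with $|h|\le\eps$.
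Their differentials therefore define an $\eps$-form $\omega_c$. It is additive
in $c$ up to $\eps$, and
\begin{equation}\label{swan}
\max(s(c),\eps)=\max(|\omega_c|,\eps).
\end{equation}

A class \emph{with coefficients in $\chi$} is an $\F_q$-class $c$ on $Y_\chi$
that is an eigenvector for $\chi$. For $\zeta\in\F_q$, put
$c_\zeta=\Tr(\zeta c)$, and let $s(c)=\max s(c_\zeta)$. Then
$\omega_{c_\zeta}=\sum_ii(\zeta)\,\omega_{c,i}$, where the \emph{component}
$\omega_{c,i}$ is an $\eps$-form for the conjugate $i\circ\chi$. Formula
\eqref{swan} holds with $\max_i|\omega_{c,i}|$ on the right. A component is
\emph{dominant} at $y$ if $|\omega_{c,i}|_y=s_y(c)>\eps$. By working near $y$,
we can take $\eps<s_y(c)$ whenever $s_y(c)>1$.

Let $Z\to Y$ be the cover defined by a nonzero $c\in H^1(Y,\F_p)$, and let $S$
be a skeleton whose preimage is a skeleton. For a point $y$ of a skeleton, put
$\can(y)=2g(y)-2+\mathrm{valence}(y)$. Pulling back to $Z$ divides the norm of a
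form by $s(c)^{1-1/p}$. The local Riemann--Hurwitz formula of \cite{CTT} thus
reads
\begin{equation}\label{RH}
(p-1)\sum_{b}\partial_b\log s(c)=\sum_{z\mapsto y}\can(z)-p\can(y),
\end{equation}
where $b$ runs through the branches of $S$ at $y$ and $\partial_b$ is the
outgoing slope. We note three consequences.
\begin{enumerate}[(a)]
\item The function $\log s(c)$ is affine on each edge. It vanishes on the edge
if and only if the edge has $p$ preimages.
\item Its minimum on $S$ is $0$. Otherwise the two skeleta would be
homeomorphic, with the same genera, and we would have $g(Z)=g(Y)$.
\item Suppose that $s_y(c)>1$ and that the branch $b$ leads into an open disc.
The preimage of this disc is a disc if and only if $m_b(\omega_c)=1$. Indeed, if
$m_b=1$, then $f$ is a coordinate on the disc. Conversely, \eqref{RH} and
$\deg\tilde\omega_c=2g(y)-2$ force $m_b=1$ outside $S$.
\end{enumerate}

\section{Exact forms on the universal topological cover}

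We show here that an exact form which decays away from an end of the tree is
almost determined, up to a scalar.

Let $\psi$ be unramified and satisfy (A) everywhere. Let $T$ be $\T(Y)$,
possibly with rays added, and let $a$ be an end of $T$. Let $\beta=\beta_a$ be a
Busemann function, with slope $-1$ towards $a$ (\emph{backward}) and slope $1$
in all other directions (\emph{forward}). A branch is \emph{ascending} for a
form if $k_b\le-1$. By (A), an $\eps$-form has an ascending branch wherever its
norm exceeds $\eps$.

A form is \emph{dominated} if $|\omega|\le e^{-\beta}$. Suppose that a dominated
$\eps$-form has $|\omega|=e^{-\beta}>\eps$ at some point. Then $k\ge1$ on the
forward branches, and $k\geq-1$ on the backward one. By (A) and (B),
\begin{equation}\label{prop}
\text{the equality $|\omega|=e^{-\beta}$ propagates backward, and forward along
good paths,}
\end{equation}
as long as $e^{-\beta}>\eps$.

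\begin{lem}\label{rigid}
Let $\Delta\subset T$ be a subtree whose point $o$ nearest to $a$ is interior to
an edge. Suppose that the forward path of length $R$ ending at $o$ is good, and
that $\eps\le e^{-R-\beta}$ on $\Delta$. Let $\omega$ and $\theta$ be dominated
$\eps$-forms on the $R$-neighbourhood of $\Delta$, with
$|\theta|_o=e^{-\beta(o)}$. Then there is $\alpha\in K$ such that $|\alpha|\le1$
and $|\omega-\alpha\theta|\le e^{-R-\beta}$ on $\Delta$.
\end{lem}

\begin{proof}
Trivialize $\psi$ on an annulus around $o$, and choose a coordinate $z$
decreasing in the forward direction. By \eqref{prop}, the term in $dz$ dominates
the Laurent expansion of $\theta$. Choose $\alpha$ so that
$\delta=\omega-\alpha\theta$ has no term in $dz$. Then $|\alpha|\leq1$ and
$h=\log|\delta|+\beta\le0$.

Suppose that $h(y)>-R$ for some $y\in\Delta$. We move from $y$ along ascending
branches, so that $|\delta|$ stays greater than $\eps$. Once we move forward, we
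can keep moving forward: at each point reached, the backward branch is not
ascending, so a forward one is. Along such a path $h$ has slope at least $2$.
Since $h\le0$, there is no ascending forward branch at a point of $\Delta$ where
$h>-R$. Hence $h$ does not decrease as we go from $y$ to $o$, and $h(o)>-R$.

By the choice of $\alpha$, the backward branch at $o$ has $k\le-2$. Move
backward. At each point reached, the branch we came from has $k\ge2$. By (B),
either the backward branch has $k\le-2$, and we continue backward, or a forward
branch is ascending, and we move forward from then on. Along this path $h$ has
slope at least $1$. After a distance $R$ it is positive, a contradiction.
\end{proof}

\begin{lem}\label{kernel}
\begin{enumerate}[\upshape(i)]
\item Let $x$ be a $K$-point of $\Omega(Y)$, viewed as an end of $T$. There is a
locally exact $\psi$-form $\omega_x$ on $\Omega(Y)\setminus\{x\}$, with a double
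pole at $x$, such that $|\omega_x|\le e^{-\beta_x}$, with equality along the
good paths from $x$.
\item Suppose that all turns of $\T(Y)$ are good, and let $a$ be an end of
$\T(Y)$. There is a locally exact $\psi$-form $\omega_a$ on $\Omega(Y)$ with
$|\omega_a|=e^{-\beta_a}$ on $\T(Y)$.
\end{enumerate}
These forms are unique up to a scalar.
\end{lem}

\begin{proof}
Uniqueness follows from lemma~\ref{rigid}. On a finite topological cover $Y_1$,
the sheaf of locally exact $\psi$-forms is $F_*L_\psi/L_{\psi^{1/p}}$, which has
Euler characteristic $0$. By (A), the norm of a nonzero section has no local
maximum. So $H^0=H^1=0$, and there is a unique locally exact form on $Y_1$ whose
only polar part is $d(1/z)$, where $z$ is a fixed parameter at $x$. From every
point, an ascending path leads to the pole. The norm is therefore at most
$e^{-\beta_x}$ on a ball whose radius tends to infinity with the girth of
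$\G(Y_1)$, where $\beta_x$ is normalized to give equality near $x$.

As the girth grows, the differences between these forms have no pole on a large
ball and are small on its boundary. By (A) they are small inside. The forms thus
converge to a form $\omega_x$, which is locally exact since the Cartier operator
is continuous. The equality in (i) follows from \eqref{prop}.

For (ii), take points $x_n$ retracting to interior points of edges and tending
to $a$. Suitable multiples of the $\omega_{x_n}$ converge, by lemma~\ref{rigid}.
\end{proof}

\section{Artin--Schreier classes of large conductor}

The classes are obtained from a character ramified along three long paths
joining two vertices. A carry in the base $p$ addition of its three exponents
prevents all the classes from being localized near the vertices, and this forces
a large conductor.

\begin{prop}\label{source}
Let $Y$ be a cover whose graph has no leaf and has a vertex of valence at least
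$4$, and let $\chi$ be an unramified character. There is a finite field $\F_q$,
containing the values of $\chi$, with the following property. Put $N=q-1$.

For every large $L$ there are a finite topological cover $Y_1$ and disjoint
embedded trees $T_1,T_2\subset\G(Y_1)$, where $T_\nu$ is the union of the
reduced paths of length $2L$ leaving a vertex $v_\nu$ by a given branch. Let
$\mathcal P$ be any set of vertices of these trees, other than $v_1$ and $v_2$,
at which $\chi$ satisfies \textup{(A)}. Then there is a character
$\chi_1:\gtemp(Y_1)\to\F_q^*$, unramified on the edges of $T_1$ and $T_2$, equal
to $\chi$ at the vertices of $\mathcal P$, and with only good turns elsewhere.
There are also a class $c$ on $Y_1$ with coefficients in $\chi_1$ and an index
$\nu$ such that, with $\rho=\max s(c)$ and $\beta=d(v_\nu,\cdot)$:
\begin{enumerate}[\upshape(i)]
\item $L/(3N)\le\log\rho<L$;
\item on $T_\nu\cap\{\beta\le L\}$ we have $s(c)\le\max(1,\rho e^{-\beta})$,
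with equality along the good paths from $v_\nu$;
\item on $\{\beta\le L/2\}$, all components of $\omega_c$ but one have norm at
most $\max(2\rho^{1/p},\rho e^{-L/(2N)})$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\F_q=\F_{p^n}$ be generated by the values of $\chi$ and by $\mu_\ell$, for
a large prime $\ell$. Then $n\ge3$. By (G1) and (G2), we can find $Y_1$ whose
graph contains two vertices $v_1,v_2$ of valence at least $4$, joined by three
internally disjoint paths of lengths
\[L<l_1,\,l_3<2L<l_2 .\]
We also require that the $2L$-neighbourhood of their union $\Theta$ be obtained
from $\Theta$ by attaching trees. Let $T_\nu$ be the tree attached to a fourth
branch at $v_\nu$.

Orient the three paths from $v_1$ to $v_2$. Choose $\chi_1$ and a conjugate
$\psi$ whose current is $(1,p-1,-p)/N$ on these paths and $0$ elsewhere. Lift
the current of $\psi^{p^i}$ to
\[j^{(0)}=\frac{(q,\;p-q,\;-p)}{N},\qquad
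  j^{(i)}=\frac{p^i\,(1,\;p-1,\;-p)}{N}\quad(1\le i\le n-1).\]
All entries lie in $p\Z_{(p)}$. They have real absolute value at most $1-1/N$,
with two exceptions: $j^{(0)}=1+1/N$ on the first path leaving $v_1$, and
$j^{(n-1)}=1+1/N$ on the third path leaving $v_2$. Call $v_1$ the \emph{source}
of the conjugate $i=0$, and $v_2$ the source of $i=n-1$. The other conjugates
have no source. Multiplying $\chi_1$ by an unramified character, we make it
equal to $\chi$ on $\mathcal P$ and generic at all other vertices.

\emph{Step 1: slopes.} Let $\omega$ be an $\eps$-form for $\psi^{p^i}$. We claim
that at every point where $|\omega|>\eps$, except at the source, $\log|\omega|$
has slope at least $1/N$ along some branch. By (A), some branch $b$ has
$k_b\le-1$. Its slope $-j_b-k_b$ is at least $1/N$, unless $j_b=1+1/N$ and
$k_b=-1$. In that case we may assume that all other branches have $k\ge1$. As we
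are not at the source, another branch $b'$ has $j_{b'}=-1-1/N$. By (B),
$k_{b'}=1$, so the slope along $b'$ is $1/N$.

Following such branches, we get $|\omega|_y\le e^{-d/N}\max|\omega|$ whenever
$|\omega|_y>\eps$, where $d$ is the distance from $y$ to the source. If there is
no source, $|\omega|\le\eps$ everywhere. Applying the claim locally to the
dominant components of a class $c$, we get in the same way
\begin{equation}\label{decay}
s_y(c)>1\ \Longrightarrow\ s_y(c)\le e^{-d(y,\{v_1,v_2\})/N}\max s(c).
\end{equation}

\emph{Step 2: an upper bound.} Let $u$ be affine on each of the three paths,
with $u(v_1)=0$ and $u(v_2)=2L/N$. Its slopes on the first and third paths lie
strictly between $1/N$ and $2/N$, and its slope on the second is less than
$1/N$. Extend $u$ to $\G(Y_1)$ by letting it decrease to $0$ with slope $1/2$ on
the attached trees. Put $u_0=u$, $u_{n-1}=-u$, and $u_i=0$ otherwise. The
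formulas for $j^{(i)}$ give $|j^{(i)}_b-\partial_bu_i|<1$ for every $b$.

By (A), $\log|\omega|+u_i$ has no local maximum where $|\omega|>\eps$. Hence
$|\omega|\le\eps e^{2L/N}$ for every $\eps$-form on $\G(Y_1)$. By \eqref{swan},
every class satisfies $\log\rho\le4L/N<L$. For $\eps=0$, we see that there is no
nonzero locally exact $\psi^{p^i}$-form on $Y_1$. The Frobenius maps
$H^1(L_{\psi^{p^{i-1}}})\to H^1(L_{\psi^{p^i}})$ are therefore injective, hence
bijective, and
\begin{equation}\label{ordinary}
\dim_{\F_q}H^1(Y_1,\chi_1)=g(Y_1)-1 .
\end{equation}

\emph{Step 3: a lower bound.} Suppose that every class has conductor $1$ on
$\{L/3<d(v_1,\cdot)<L/2\}$. Choose in this region a sphere around $v_1$ that
contains no vertex, and choose small annuli around its $t$ points. All classes
vanish on these annuli. The character $\chi_1$ is ramified on three of them and
trivial on the others.

Cut $Y_1$ along the annuli into two open sets $U_1\ni v_1$ and $U_2$, and glue a
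disc to each end. We obtain proper curves $\widehat U_1$ and $\widehat U_2$, the
second possibly disconnected. The character extends to each $\widehat U_\nu$
with three points of tame ramification, and the classes extend by zero. The
dimension of $H^1(\widehat U_\nu,\chi_1)$ is at most $h^1(\widehat U_\nu,L_i)$
for every $i$, where $L_i$ is the sheaf of regular $\psi^{p^i}$-functions. Now
$-\deg L_i$ is the sum of the fractional parts of the entries of $\pm j^{(i)}$.
For either sign, this sum is $1$ for one of the two indices $i=0$ and $i=n-1$.

The sum of $g-1$ over the components of $\widehat U_1\sqcup\widehat U_2$ is
$g(Y_1)-1-t$. Let $h^0$ be the number of these components on which $\chi_1$ is
trivial. The Mayer--Vietoris sequence and the Riemann--Roch theorem give
\[\dim_{\F_q}H^1(Y_1,\chi_1)\le(t-3-h^0)+\big(g(Y_1)-1-t+2+h^0\big)=g(Y_1)-2,\]
which contradicts \eqref{ordinary}. So some class $c$ has conductor greater than
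$1$ at distance at least $L/3$ from $v_1$ and $v_2$. With \eqref{decay}, this
completes the proof of (i).

\emph{Step 4: the shape of $s(c)$.} By \eqref{decay}, the maximum $\rho$ is
attained at some $v_\nu$. Only one conjugate has its source there, and
$d(v_1,v_2)>L$, so step~1 gives (iii).

Inside $T_\nu$ we have $j=0$. Wherever $s(c)>1$, the function $\log s(c)$ thus
has slope at least $1$ along some branch. A path following such branches has
length less than $L$, by (i). If it starts in $\{\beta\le L\}$, it must
therefore leave $T_\nu$ through $v_\nu$. This is the inequality in (ii).

At $v_\nu$, all slopes of the dominant component are at most $0$. So $k\ge-1$ on
the exceptional branch and $k\ge1$ on the others. By (B), $k=1$ on the branch of
$T_\nu$. The equality now spreads along good paths, by \eqref{prop} applied
locally to the dominant components.
\end{proof}

\section{Metric of the graph of the stable reduction}

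Formula \eqref{RH} lets us transport through $\phi$ the slopes of the conductor
just constructed. We deduce that $\phi$ preserves the metric, and then that it
preserves all conductors.

\subsection{Lengths}

\begin{thm}\label{metric}
There is $\kappa>0$ such that, for every cover $Y$, the isomorphism
$\G(Y)\simeq\G(Y')$ multiplies the lengths of all edges by $\kappa$.
\end{thm}

\begin{proof}
By proposition~\ref{graphs}, the assertion descends along \'etale Galois covers
with the same $\kappa$. The same holds for a Galois cover $Z\to Y$ that is
ramified at the cusps: a vertex or edge of $\G(Y)$ is again the image of
vertices or edges of $\G(Z)$, as detected by decomposition groups, and lengths
are again multiplied by the orders of the stabilizers. It therefore suffices to
treat a single large cover $Y$.

Apply proposition~\ref{source} with $\mathcal P=\emptyset$, and put
$T^0=T_\nu\cap\{\beta\le L\}$. On $T^0$ we have
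$\log s(c)=\max(0,\log\rho-\beta)$. By \eqref{prop}, a component that is
dominant at a point of $T^0$ is dominant all the way back to $v_\nu$. By (iii),
there is only one. Hence $s(c_\zeta)=s(c)$ on $T^0$ for all $\zeta\ne0$.

Let $Z\to Y_1$ be a Galois cover trivializing $\chi_1$ and $c$, and let
$S=\G(Z)/\Gal(Z/Y_1)$. The function
\[f=\frac1N\sum_{\zeta\ne0}\log s(c_\zeta)\]
is invariant under the Galois group of $(Y_1)_{\chi_1}\to Y_1$, so it is a
function on $S$. Define $f'$ on $S'$ in the same way. Both are affine on the
edges, and they vanish on corresponding edges, by \S\ref{AS}(a). Sum \eqref{RH}
over $\zeta$ and over the fibres of $(Y_1)_{\chi_1}\to Y_1$. By
proposition~\ref{graphs}, we find that $f$ and $f'$ have the same sum of
outgoing slopes at corresponding vertices.

The part of $S$ that retracts to $T^0\setminus\{v_\nu\}$ is a finite tree, and
both functions vanish on the edges at depth $L$. Working inwards, we see that
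they have the same slopes on all of $T^0$. Consequently the points of $T^0$ at
distance $r=\log\rho$ from $v_\nu$, which are vertices of $S$, correspond to
points at one and the same distance $r'=f'(v_\nu')$ from $v_\nu'$.

Let $C$ be a closed reduced path of $\G(Y)$, of length $l(C)$ in $Y$ and $l'(C)$
in $Y'$. By (G1), $T^0$ contains a path of length $r$ from $v_\nu$ which winds
around $C$ after a bounded initial segment. Hence $r'/r=l'(C)/l(C)+O(1/r)$.
Since $r\to\infty$ with $L$, the ratio $\kappa=l'(C)/l(C)$ is independent of
$C$. Finally, on a graph with valences at least $3$, a function on the edges
whose sum along every cycle of every finite cover vanishes is zero
\cite[prop.~3.4.8]{Lep}. We apply this to $l'-\kappa l$.
\end{proof}

From now on we rescale the absolute value of $K'$ so that $\kappa=1$.

\subsection{Conductors}

Let $\Sigma(Y)\subset Y$ be the union of the skeleta $\G(Z)/\Gal(Z/Y)$, for
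$Z\to Y$ \'etale and Galois. We now have isometries $y\mapsto y'$ from
$\Sigma(Y)$ to $\Sigma(Y')$. They are compatible with \'etale covers, and they
lift to the universal topological covers.

\begin{prop}\label{cond}
For $c\in H^1(Y,\F_p)$ and $y\in\Sigma(Y)$, we have $s_y(c)=s_{y'}(c')$.
\end{prop}

\begin{proof}
On a sufficiently large skeleton $S\subset\Sigma(Y)$, the difference
$\log s(c)-\log s(c')$ is harmonic, by \eqref{RH}. So it is constant. Both terms
have minimum $0$, by \S\ref{AS}(b).
\end{proof}

We need a local version. Let $\Delta\subset\T(Y)$ be a bounded open subtree, and
let $U\subset\Omega(Y)$ be the set of points that retract to it. A \emph{chart}
of $\Delta$ is a finite \'etale cover $Z\to Y$ with an open immersion $U\to Z$
over $Y$. It is given by a component of degree $1$ of $Z\times_YU\to U$. Such
components can be read on the skeleta, so $\phi$ transports charts.

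A \emph{matched pair} on $\Delta$, or on a subset of $\Delta$, is a pair
$(c,c')$ obtained by restricting a class on a chart $Z$ and the corresponding
class on $Z'$. The coefficients are in $\F_p$ or in a character of $\gtemp(Y)$.
Two charts are dominated by a third, so matched pairs form a group. They are
stable under translation by $\Gamma(Y)$, and by $\Gal(\Omega(Y)/X)$ if $Y$ is
Galois. By proposition~\ref{cond}, they satisfy $s(c)=s(c')$.

\begin{cor}\label{deep}
Let $Y$, $\chi$ and $\F_q$ be as in proposition~\ref{source}, and suppose that
$\chi$ satisfies \textup{(A)} everywhere. Let $o$ be an interior point of an
edge of $\T(Y)$, let $T_o$ be one of the two half-trees that it bounds, and put
$\beta=d(o,\cdot)$. For all $R,\eps>0$, there are $\rho>1/\eps$ and a matched
pair $(c,c')$ on $T_o\cap\{\beta\le R\}$, with coefficients in $\chi$ over
$\F_q$, such that:
\begin{enumerate}[\upshape(i)]
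\item $s(c)\le\rho e^{-\beta}$, with equality along the good paths from $o$;
\item the components of $\omega_c$ are $\eps\rho$-forms, and all but one have
norm at most $\eps\rho$.
\end{enumerate}
\end{cor}

\begin{proof}
By (G1), each of $T_1$ and $T_2$ contains a copy of
$T_o\cap\{\beta<R+1\}$, pointing away from its root and at bounded distance from
it. Let $\mathcal P$ be the set of vertices of these two copies, and let $L$ be
large. On the copy in $T_\nu$, the character $\chi_1\chi^{-1}$ is trivial. The
cyclic cover that it defines therefore gives a chart, on which $c$ has
coefficients in $\chi$.
\end{proof}

\section{Visible points}

We now construct infinitely many $K$-points that can be followed through $\phi$.
They are the zeros of limits of the forms $\omega_c$. The corresponding covers
are close to a power of Frobenius, and their skeleta have long branches pointing
at these zeros.

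\subsection{Limit forms}

Let $Y_0$ be a large Galois cover of $X$. By lemma~\ref{generic}, it has an
unramified character $\chi_0$, of prime order $\ell$, which satisfies (A) and
for which all turns of $\T(Y_0)$ are good. Let $Y$ be the maximal unramified
abelian cover of $Y_0$ of exponent $\ell$. It is large and Galois over $X$, and
such covers are cofinal. We fix $Y$ until the end of \S\ref{torelli}, and write
\[\Omega=\Omega(Y),\quad\T=\T(Y),\quad\Gamma=\Gamma(Y),\quad
G=\Gal(Y/X),\quad\widetilde G=\Gal(\Omega/X).\]

Let $a$ be the repelling end of a nontrivial element of $\Gamma(Y_0)$. Apply
corollary~\ref{deep} to $(Y_0,\chi_0)$, with $o$ tending to $a$, with $T_o$
pointing away from $a$, and with $R$ and $1/\eps$ growing fast. Along a
subsequence, the dominant component belongs to a fixed conjugate of $\chi_0$. By
lemma~\ref{rigid}, it converges after rescaling to the form $\omega_a$ of
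lemma~\ref{kernel}. Let $\eta$ be the pullback of $\omega_a$ to $\Omega$, where
$\chi_0$ is trivial. Taking traces to $\F_p$, we get matched pairs $(c_n,c_n')$
on subtrees exhausting $\T$, and constants $\alpha_n$, such that
\begin{equation}\label{limit}
|\alpha_n|\to\infty,\qquad \alpha_n^{-1}\omega_{c_n}\to\eta
\quad\text{uniformly on bounded subtrees.}
\end{equation}
Here the precision of $\alpha_n^{-1}\omega_{c_n}$ also tends to $0$.

Let $\E$ be the $\F_p$-vector space spanned by the $\widetilde G$-translates of
$\eta$. A $K$-point of $\Omega$ is \emph{visible} if it is a zero of a nonzero
element of $\E$.

\begin{lem}\label{many}
The visible points have an accumulation point in $\Omega(K)$.
\end{lem}

\begin{proof}
By the uniqueness of $\omega_a$, some translate of $\eta$ is $\lambda\eta$, with
$0<|\lambda|<1$. So $\lambda\E\subset\E$. Let $\eta_1$ be the translate of
$\eta$ by an element of $\Pi_{Y_0}$ that moves $a$. It comes from a form
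$\omega_{a_1}$ with $a_1\neq a$. The function $f=\eta_1/\eta$ is meromorphic on
$\Omega(Y_0)$, and $\log|f|=\beta_a-\beta_{a_1}$ on $\T(Y_0)$.

If $f$ had neither zeros nor poles, its reduction at a vertex of the line from
$a$ to $a_1$ would have a divisor of the form $2b-2b'$. This is impossible,
since $Y_0$ is large. So $f$ or $1/f$ has a zero. Near this zero it takes the
value $\lambda^n$, for every large $n$, and it does so at visible points.
\end{proof}

\subsection{Covers close to Frobenius}

Let $\E_0\subset\E$ be a subgroup of finite order $Q$. Let $T^+$ be the union of
$\T$ and of the rays leading to the zeros of the nonzero elements of $\E_0$.

\begin{lem}\label{frob}
Let $\Delta\subset T^+$ be a bounded subtree and let $\eps>0$. There are a chart
$Z_0$ containing $\Delta$ and an \'etale Galois cover $Z\to Z_0$, with group
$H=\Hom(\E_0,\F_p)$, that have the following properties.
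\begin{enumerate}[\upshape(i)]
\item Above the set of points retracting to $\Delta$, the graph $\G(Z)$ is the
preimage $\widetilde\Delta$ of $\Delta$.
\item The map $\widetilde\Delta\to\Delta$ is a homeomorphism that multiplies
lengths by $Q$. At type~2 points, the residue extension is purely inseparable of
degree $Q$.
\item We have $|\tau g-g|\le\eps|g|$ at the points of $\widetilde\Delta$, for
every function $g$ and every $\tau\in H$. This remains true after base change by
a cyclic cover of degree prime to $p$.
\end{enumerate}
The same properties hold for $Z'\to Z_0'$ above $\Delta'$.
\end{lem}

\begin{proof}
Write a basis of $\E_0$ in terms of translates of $\eta$, and form the same
combinations of translates of $c_n$. For large $n$, we get on a common chart
$Z_0$ classes $c_n(\xi)$, additive in $\xi\in\E_0$. They define $Z$. By
\eqref{limit} and the maximum principle, $\alpha_n^{-1}\omega_{c_n(\xi)}$ tends
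to $\xi$ on $\Delta$. So for large $n$ and $\xi\ne0$, the conductor of
$c_n(\xi)$ on $\Delta$ is $|\alpha_n\xi|\geq\eps^{-Q}>1$ (we may assume
$\eps<1$), and its form has the same reductions as $\xi$.

At a type~2 point of $\Delta$, no nontrivial character of $H$ is then trivial on
inertia. The inertia group is $H$, and there is no defect, which gives (ii).

The extension of valuation rings at such a point is generated by one element
$t$. Put $\iota=\max_\tau|\tau t-t|$. The $\tau$ with $|\tau t-t|<\iota$ form a
proper subgroup, which lies in a subgroup $H_0$ of index $p$. Let $s$ be the
conductor of the extension with group $H/H_0$, and let $\tau\notin H_0$. The
Artin--Schreier equation shows that $\tau$ moves the integers of this extension
by at most $s^{-1/p}$. Apply this to the coefficients of the minimal polynomial
of $t$ over it, and evaluate at $t$. We get
\[\iota^{Q/p}=\prod_{\sigma\in\tau H_0}|t-\sigma t|\le s^{-1/p},\]
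so $\iota\le\eps$. This proves (iii) at type~2 points, and hence everywhere by
continuity. A tame base change does not alter the conductors.

For (i), consider a branch $b$ at a point of $\Delta$ that leads into an open
disc $D$ disjoint from $\T$. If $b$ lies in $T^+$, some $\xi$ has $m_b\ge2$. By
\S\ref{AS}(c), the stable skeleton of a subcover of degree $p$ enters the
preimage of $D$, and then so does $\G(Z)$. Otherwise, the preimage of $D$ in
every subcover of degree $p$ is a disc. The cohomology $H^1(-,\Z/\ell)$ of its
preimage in $Z$ is spanned by the invariants of the subgroups of index $p$, so
it vanishes. This preimage has a single end, by (ii), so it is a disc.

In particular $\Delta$ lies above $\Sigma(Y)$, and $\Delta'$ is defined.
Property (i) passes to $Z'$ by proposition~\ref{graphs}. Properties (ii) and
(iii) only used the lower bound on the conductors, which passes to $Z'$ by
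proposition~\ref{cond}.
\end{proof}

The ray leading to a visible point $x$ therefore lies above $\Sigma(Y)$. It
corresponds to a ray of infinite length in an open disc of $\Omega'$, which ends
at a $K'$-point $x'$. The map $x\mapsto x'$ is injective and
$\widetilde G$-equivariant.

\begin{lem}\label{norm}
In the situation of lemma~\ref{frob}, let $\psi$ be a conjugate of an unramified
character of $\gtemp(Y)$, and let $M\geq1$. To each locally exact $\psi$-form
$\theta$ on $\widetilde\Delta$, of norm at most $M$, one can attach an
$\eps'$-form $\Nm\theta$ on $\Delta$ for the character $\psi^Q$, where
$\eps'=(2M)^Q\eps$. Up to $\eps'$, and for forms of norm at most $M$, the map
$\Nm$ is additive, $\Nm(\mu\theta)=\mu^Q\Nm\theta$ for constants $\mu$, and
$|\Nm\theta|=|\theta|^Q$.
\end{lem}

\begin{proof}
By \eqref{dist}, we have locally $\theta=dg$, with $|g|\le2M$. Put
$\Nm\theta=d(\Nm g)$, where $\Nm g=\prod_{\tau\in H}\tau g$. By (iii),
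$|\Nm g-g^Q|\le\eps'$, so $\Nm$ is additive up to $\eps'$. It sends $p$-th
powers to $p$-th powers. Hence $\Nm\theta$ is well defined up to $\eps'$. At a
type~2 point, choose $g$ with $|g|=|dg|$. Its reduction is not a $p$-th power.
By (ii), raising to the power $Q$ is an isomorphism from the upper residue field
to the lower one. So the reduction of $\Nm g$ is not a $p$-th power either, and
$|d\Nm g|=|g|^Q$.
\end{proof}

\section{Reconstruction of the curve}

By lemma~\ref{many}, we can choose two disjoint $\widetilde G$-stable sets $V$
and $W$ of visible points, both infinite modulo $\Gamma$, which meet only
finitely many $\Gamma$-orbits of components of $\Omega\setminus\T$. By
lemma~\ref{generic}, there is an unramified character $\chi$ of $\gtemp(Y)$ that
satisfies (A), and for which all turns are good in the union of $\T$ and of the
rays leading to $V\cup W$. We require the same on $Y'$.

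For a conjugate $\psi$ of $\chi$ and $x\in V$, the form $\omega_x$ of
lemma~\ref{kernel} has norm $e^{-\beta_x}$ on these rays. So it does not vanish
on $W$. Fix $x_0\in V$ and $y_0\in W$, and define the \emph{periods}
\[r^\psi_{xy}=\frac{(\omega_x/\omega_{x_0})(y)}{(\omega_x/\omega_{x_0})(y_0)}\in K^*
\qquad(x\in V,\ y\in W).\]
Define $r'^{\,\psi'}_{xy}\in K'^*$ in the same way, using the points $x'$ and
$y'$.

\subsection{Comparison of the periods}

\begin{prop}\label{periods}
There are conjugates $\psi$ and $\psi'$ of $\chi$, with values in $K$ and $K'$,
such that $|P(r^\psi)|=|P(r'^{\,\psi'})|$ for every polynomial $P$ over $\F_p$
in variables indexed by $V\times W$.
\end{prop}

The idea is as follows. In the cover of lemma~\ref{frob}, a form can enter along
the ray of $x$ and leave along the ray of $y$. Closing these paths into loops,
we get deck transformations that multiply the form by constants, and these
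constants encode the periods. Composing loops multiplies the constants, adding
classes adds them, and the conductor measures the result.

\begin{proof}
There are finitely many pairs $(\psi,\psi')$, so for this proof we may replace
$V$ and $W$ by finite subsets containing $x_0$ and $y_0$. Choose $\E_0$ such
that $T^+$ contains the rays leading to their points. Let $R$ be large, and let
$\Delta$ be the ball of radius $R$ in $T^+$ around a fixed vertex. Normalize the
$\beta_x$ to vanish at this vertex. Take $Z$ and $\widetilde\Delta$ as in
lemma~\ref{frob}, with $\eps$ so small that the error in lemma~\ref{norm}, for
$M=e^{2R}$, is at most $e^{-3R}$. We write $u\sim v$ if $u/v\to1$ as
$R\to\infty$. The integer $Q$ does not depend on $R$.

\emph{Step 1: the loops.} The leaves of $\G(Z)$ have positive genus, and none of
them lies in $\widetilde\Delta$. Take an unramified cyclic cover that is
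nontrivial exactly at the leaves. Its graph has no leaf, and it contains a copy
of $\widetilde\Delta$, which has a vertex of valence at least $4$. By (G1) and
(G2), it has a finite topological cover $Z_1$ whose graph contains the union of:
\begin{itemize}
\item a copy of $\widetilde\Delta$;
\item a segment $[o,o_1]$ of length at least $R$, whose ends are interior to
edges;
\item a tree of paths that continue this segment from $o_1$ and enter
$\widetilde\Delta$ along the rays of the points $x\in V$;
\item a tree of paths that leave $\widetilde\Delta$ along the rays of the points
$y\in W$ and merge into the segment at $o$.
\end{itemize}
These four pieces meet only at their extremities. Let
$\gamma_{xy}\in\Gamma(Z_1)$ be the loop based at $o$ that enters
$\widetilde\Delta$ by $x$ and leaves it by $y$.

Let $\chi_1$ be the pullback of $\chi$ to $Z_1$, twisted generically at the
vertices outside $\widetilde\Delta$. By lemma~\ref{frob}(ii), the residue curves
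of $\widetilde\Delta$ are Frobenius twists of those of $\Delta$. Hence $\chi_1$
satisfies (A) everywhere and all the loops $\gamma_{xy}$ are good, both on $Z_1$
and on $Z_1'$. Let $\F_q$ be the field given by corollary~\ref{deep} for
$(Z_1,\chi_1)$.

\emph{Step 2: their multipliers.} Lift $[o,o_1]$ to $\T(Z_1)$. Let
$T_{o_1}\subset T_o$ be the forward half-trees, and put $\beta=d(o,\cdot)$. Fix
an embedding $i:\F_q\to K$. Apply lemma~\ref{kernel} to a point that retracts
just behind $o$. It gives a dominated locally exact $i\chi_1$-form
$\theta=\theta_i$ on $T_o$, of norm $e^{-\beta}$ along good paths. (We choose
the lift of $o$ and add a bounded constant to $\beta$, if necessary, so that
this normalization is possible; the same convention applies below.) Each
$\gamma_{xy}$ maps both half-trees into themselves. By lemma~\ref{rigid}, there
is a constant $\lambda_{xy}$, of absolute value
$e^{-\mathrm{length}(\gamma_{xy})}$, such that
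\begin{equation}\label{mult}
|w^*\theta-\lambda_w\theta|\le e^{-R}|\lambda_w|e^{-\beta}\quad\text{on }T_{o_1}
\end{equation}
holds for $w=\gamma_{xy}$ and $\lambda_w=\lambda_{xy}$. By induction,
\eqref{mult} holds for every positive word $w$ in the $\gamma_{xy}$, where
$\lambda_w$ is the corresponding product. We claim that, uniformly in $i$,
\begin{equation}\label{cross}
t^i_{xy}:=\frac{\lambda_{xy}\lambda_{x_0y_0}}{\lambda_{x_0y}\lambda_{xy_0}}
\quad\text{satisfies}\quad(t^i_{xy})^Q\sim r^\psi_{xy},
\quad\text{where }\psi=(i\chi)^Q .
\end{equation}

Identify $\widetilde\Delta$ with its lift reached from $o$ through $x_0$. The
element $g_x=\gamma_{xy}\gamma_{x_0y}^{-1}$ does not depend on $y$, and it
carries this lift to the one reached through $x$. Put
$\theta_x=b_x\,g_x^*\theta$, where the constant $b_x$ is chosen so that
$|\theta_x|\le e^{-\beta_x/Q}$ on $\widetilde\Delta$, with equality on the paths
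from $x$ to $W$.

Let $m_y$ be the point of the ray of $y$ at distance $R/2$ from the centre of
$\Delta$, and let $\tilde m_y\in\widetilde\Delta$ lie above it. Apply
lemma~\ref{rigid} to the half-tree beyond $\tilde m_y$, with $R/(3Q)$ in place
of $R$. It gives a constant $\mu_{xy}$ such that
$\theta_x=(1+o(1))\mu_{xy}\theta_{x_0}$ along the good paths from $\tilde m_y$.
Evaluating at $\gamma_{x_0y}(o_1)$, we get
$b_x\lambda_{xy}\sim\mu_{xy}b_{x_0}\lambda_{x_0y}$. Thus
$t^i_{xy}\sim\mu_{xy}/\mu_{xy_0}$.

Now apply lemma~\ref{rigid} in $\Omega$, to the forms $\Nm\theta_x$ and
$\omega_x$ and to the ball of radius $R/2$. It gives a constant $a_x\neq0$ such
that $\Nm\theta_x=(1+o(1))a_x\omega_x$ at every $m_y$. At $m_y$ we also have
$\Nm\theta_x=(1+o(1))\mu_{xy}^Q\Nm\theta_{x_0}$, by lemma~\ref{norm}. Since
$m_y$ tends to $y$,
\[\mu_{xy}^Q\sim\frac{a_x}{a_{x_0}}\cdot\frac{\omega_x}{\omega_{x_0}}(y).\]
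This proves \eqref{cross}. The same construction on $Z_1'$ gives forms
$\theta'_{i'}$ and numbers $t'^{\,i'}_{xy}$, for the embeddings
$i':\F_q\to K'$.

\emph{Step 3: conductors.} Let $P$ be a polynomial of degree $d\leq R$, and put
$\Lambda=\prod_{x,y}(\lambda_{x_0y}\lambda_{xy_0})^d$. Clearing denominators, we
write
\[\Lambda\,P(t^i)=\sum_wn_w\lambda_w ,\]
where the positive words $w$ and the coefficients $n_w\in\F_p$ depend only on
$P$. The number $|\Lambda|$ is the same for all $i$ and $i'$. For fixed $P$, the
ratios $|\lambda_w/\Lambda|$ are bounded as $R\to\infty$, by \eqref{cross}.

Apply corollary~\ref{deep} to $(Z_1,\chi_1,T_o)$. Take the depth so large that
the $R$-neighbourhoods of the points $w(o_1)$ are included, for all $P$ of
degree at most $R$, and then take $\eps$ small enough. We get a matched pair
$(c,c')$ with $s(c')=s(c)\le\rho e^{-\beta}$. By lemma~\ref{rigid}, there are
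constants $\alpha_i$ and $\alpha'_{i'}$, of absolute value at most $\rho$, such
that
\[|\omega_{c,i}-\alpha_i\theta_i|\le\rho e^{-R-\beta},\qquad
|\omega_{c',i'}-\alpha'_{i'}\theta'_{i'}|\le\rho e^{-R-\beta}\]
at $o_1$ and at all the $w(o_1)$. One index $i_0$ has $|\alpha_{i_0}|=\rho$, and
the other $\alpha_i$ are $o(\rho)$.

The classes $\sum n_ww^*c$ and $\sum n_ww^*c'$ form a matched pair near $o_1$,
so they have the same conductor there. Compute it by \eqref{swan} and
\eqref{mult}, and divide by $\rho|\Lambda|e^{-\beta(o_1)}$. The precision in
\eqref{swan} is of the order of $\rho^{1/p}$, which is negligible for large
$\rho$. We obtain
\[|P(t^{i_0})|=\max_{i'}\frac{|\alpha'_{i'}|}{\rho}\,|P(t'^{\,i'})|+o(1).\]
Raise this to the power $Q$, and use $P(t)^Q=P(t^Q)$ and \eqref{cross}. Group
the $i'$ according to the conjugate $\psi'=(i'\chi)^Q$. Along a subsequence of
values of $R$, the conjugate $\psi=(i_0\chi)^Q$ is constant and the largest
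coefficient in each group converges. Hence, for all $P$,
\[|P(r^\psi)|=\max_{\psi'}a_{\psi'}|P(r'^{\,\psi'})|,\]
with real numbers $a_{\psi'}\ge0$ that do not depend on $P$.

Let $J$ be the set of $\psi'$ with $a_{\psi'}>0$. Replacing $P$ by its powers,
we get $|P(r^\psi)|=\max_{J}|P(r'^{\,\psi'})|$. Suppose that for each
$\psi'\in J$ some polynomial $P$ satisfied $|P(r'^{\,\psi'})|<|P(r^\psi)|$. The
product of these polynomials would violate the last equality. So some
$\psi'\in J$ has the required property.
\end{proof}

\subsection{The periods determine the curve}\label{torelli}

We return to the infinite sets $V$ and $W$. Proposition~\ref{periods} identifies
isometrically the closed subfields generated by the periods in $K$ and in $K'$.
The completed tensor product of $K$ and $K'$ over this subfield is nonzero, so
its Berkovich spectrum is not empty. We obtain a complete algebraically closed
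extension $\KK$ of both fields in which $r^\psi_{xy}=r'^{\,\psi'}_{xy}$ for all
$x$ and $y$.

\begin{prop}\label{iso}
There is a $G$-equivariant isomorphism $Y_\KK\simeq Y'_\KK$.
\end{prop}

\begin{proof}
The group $\Gamma$ acts freely on $V$ and $W$. Choose the forms $\omega_x$ in a
$\Gamma$-equivariant way, and likewise choose bases of the fibres of
$\Omega^1\otimes L_\psi$ at the points of $W$. Then
$S(x,y)=\omega_x(y)\in\KK^*$ is a $\Gamma$-invariant function on $V\times W$.
Define $S'$ in the same way. The equality of the periods means that
\[S'(x,y)=g(x)h(y)S(x,y)\]
for some functions $g$ and $h$. By invariance, $g(\gamma x)=u(\gamma)g(x)$ for a
character $u:\Gamma\to\KK^*$. The absolute value of $S(\gamma x,y)/S(x,y)$ is
the limit of $e^{\beta_x-\beta_x\circ\gamma^{-1}}$ along the ray of $y$. It is
the same for $S'$, so $|u|=1$.

Since $|\omega_x|\le e^{-\beta_x}$, the Poincar\'e series
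\[\sigma_x=\sum_{\gamma\in\Gamma}u(\gamma)\,\omega_{\gamma x},\qquad
\sigma'_x=\sum_{\gamma\in\Gamma}\omega'_{\gamma x'}\]
converge. They define rational sections of line bundles on $Y_\KK$ and $Y'_\KK$
that do not depend on $x$. Their polar divisors are $2\bar x$ and $2\bar x'$,
where a bar denotes the image in the proper curve. Moreover,
$\sigma'_x(y')=g(x)h(y)\sigma_x(y)$ for $y\in W$. For each $x$, the equation
\begin{equation}\label{curve}
\frac{\sigma'_x}{\sigma'_{x_0}}=\frac{g(x)}{g(x_0)}\cdot\frac{\sigma_x}{\sigma_{x_0}}
\end{equation}
on $Y_\KK\times Y'_\KK$ is thus satisfied by all but finitely many of the points
$(\bar y,\bar y')$. It is a nontrivial equation if $\bar x\ne\bar x_0$. So some
irreducible curve contains infinitely many of these points. Let $D$ be its
normalization. The projections $\pi:D\to Y_\KK$ and $\pi':D\to Y'_\KK$ are
finite, and \eqref{curve} holds on $D$ for every $x\in V$.

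The divisor $\pi'^*\mathrm{div}(\sigma'_x)-\pi^*\mathrm{div}(\sigma_x)$ is
therefore independent of $x$. Comparing poles outside its support, we find that
$\pi^*\bar x=\pi'^*\bar x'$ for all but finitely many $\bar x\in V/\Gamma$. The
map $(\pi,\pi')$ is an immersion outside a finite set, so this divisor is a
single reduced point for almost all $\bar x$. Hence $\pi$ and $\pi'$ have degree
$1$. The isomorphism $\pi'\pi^{-1}$ sends $\bar x$ to $\bar x'$ for almost all
points of the infinite $G$-stable set $V/\Gamma$. It therefore commutes
with~$G$.
\end{proof}

\subsection{Passage to the limit}

\begin{thm}\label{main}
Let $K$ and $K'$ be algebraically closed fields of characteristic $p>0$,
complete for nontrivial absolute values. Let $X/K$ and $X'/K'$ be hyperbolic
curves, and let $\phi:\gtemp(X)\to\gtemp(X')$ be an isomorphism of topological
groups. Suppose that $\gtemp(X)$ is not compact. Then, after raising the
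absolute value of $K'$ to a suitable positive power, there are a complete
algebraically closed field $\KK$, isometric embeddings of $K$ and $K'$ into
$\KK$, and a $\KK$-isomorphism $X_\KK\to X'_\KK$ that induces $\phi$ up to an
inner automorphism.
\end{thm}

\begin{proof}
For $Y$ in our cofinal family, the $G$-equivariant isomorphisms from $Y$ to $Y'$
are represented by a finite algebra over $K\otimes_{\F_p}K'$. Consider the
multiplicative seminorms on this algebra that induce the given absolute values
on $K$ and $K'$. They form a compact space, which is not empty by
proposition~\ref{iso}. As $Y$ varies, these spaces form a projective system. A
point of the limit gives a single field $\KK$ and a compatible system of
equivariant isomorphisms $Y_\KK\simeq Y'_\KK$.

Take quotients by $G$. The cusps are the branch points of all sufficiently deep
covers, so we get an isomorphism $f:X_\KK\to X'_\KK$. Neither the tame covers of
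$X$ nor their skeleta change under extension to $\KK$. So $f$ induces an
isomorphism $f_*:\Pi\to\Pi'$. By construction, $f_*$ differs from $\phi$ by
conjugation by an element $g$ of the profinite completion of $\Pi$, which
normalizes $\Pi$.

A nonabelian free group of finite rank is its own normalizer in its profinite
completion \cite[lem.~6.1]{Moc}. For each $Y$, the group $\Gamma$ is such a
group, and it is normal of finite index in $\widetilde G$. The image of $g$ in
the completion of $\widetilde G$ thus lies in $\widetilde G$. Since
$\Pi=\varprojlim\widetilde G$, we conclude that $g\in\Pi$.
\end{proof}

Let us make the hypothesis explicit. If the stable marked reduction of a tame
cover of $X$ has a node, the construction of large covers in \S\ref{covers}
yields a graph with a cycle, and $\Pi$ is not compact. So if $\Pi$ is compact,
every tame Galois cover has good reduction. Its Galois group acts faithfully on
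the reduction, and the specialization map of tame fundamental groups is an
isomorphism. Tamagawa proved that this cannot happen when the special fibre is
defined over $\overline\F_p$ and the generic fibre is not
\cite[th.~8.1]{Tam04}. Therefore, \emph{if the residue field of $K$ is
$\overline\F_p$, theorem~\ref{main} applies to every hyperbolic curve that is
not defined over $\overline\F_p$.}

\begin{cor}\label{local}
Let $K$ be the completion of $\overline{\F_p((t))}$. Let $X$ and $X'$ be
hyperbolic curves over $K$, both defined over $\overline{\F_p((t))}$, and
suppose that $X$ is not defined over $\overline\F_p$. Then every outer
isomorphism $\gtemp(X)\simeq\gtemp(X')$ is induced by an isomorphism of schemes
$X\simeq X'$ lying over a continuous automorphism of $K$.
\end{cor}

\begin{proof}
Apply theorem~\ref{main}. The fields of moduli of $X$ and $X'$ have the same
image in $\KK$. Each contains an element of $\overline{\F_p((t))}$ that is
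transcendental over $\F_p$, so each has $K$ as its completed algebraic closure.
The two embeddings of $K$ into $\KK$ therefore have the same image. The
isomorphism is defined over this image, since the scheme of isomorphisms is
finite.
\end{proof}

\section{Case of a Mumford curve in mixed characteristic}

For Mumford curves in mixed characteristic, the torsors of \cite{Lep} can play
the role of our classes of large conductor. The periods are then the multipliers
of the Schottky group, and composing loops compares them directly. We normalize
the absolute values by $|p|=1/p$.

\begin{thm}\label{mixed}
Let $K$ and $K'$ be complete algebraically closed fields of mixed characteristic
$(0,p)$, and let $X/K$ and $X'/K'$ be proper Mumford curves of genus at least
$2$. Let $\phi:\gtemp(X)\to\gtemp(X')$ be an isomorphism. Then $X$ and $X'$
become isomorphic over a common complete valued extension of $K$ and $K'$, by an
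isomorphism that induces the same map $\G(X)\simeq\G(X')$ as $\phi$.
\end{thm}

\begin{proof}
Proposition~\ref{graphs} holds for proper curves in this setting too. We thus
have two Schottky embeddings of one free group $\Gamma$, and an equivariant
isomorphism between their trees. It induces an equivariant bijection
$a\mapsto a'$ between their limit sets. Place a pair of corresponding limit
points at $\infty$. For a divisor $\mu=\sum n_a[a]$ of degree $0$, supported on
finite limit points, put
\[f_\mu=\prod(z-a)^{n_a},\qquad D(\mu)=\sum n_aa .\]

Let $v$ be a vertex of the tree. We claim that $f_\mu$ is a $p^h$-th power in
$\mathcal H(v)$ if and only if $f'_\mu$ is one in $\mathcal H(v')$. By (G1) and
(G2), the current of $f_\mu$ agrees, on any given ball, with a current that is
invariant under a subgroup of finite index. This current defines a
$\Z/p^h$-torsor on a finite topological cover \cite[prop.~3.4.1]{Lep}. If the
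ball is large, this torsor splits at $v$ exactly when $f_\mu$ is a $p^h$-th
power there \cite[cor.~3.4.4]{Lep}. The current of a torsor is given by its cup
products with the topological torsors. Since $\phi$ acts on
$H^2\simeq\Z/p^h$ by a unit, it multiplies currents by a unit. It also preserves
splitting at a vertex, so the claim follows.

Let $v_n$ be the vertices of a ray leading to $\infty$. For large $n$, they
correspond to discs $|z|\le R_n$. Let $h_n$ be the supremum of the $h$ for which
$f_\mu$ is a $p^h$-th power at $v_n$. We have $f_\mu=1-D(\mu)/z+O(z^{-2})$.
Moreover, the map $z\mapsto z^{p^h}$ splits above the point of centre $1$ and
radius $r<1$ exactly when $r<p^{-h-1/(p-1)}$ \cite[chap.~3]{Lep}. For large $n$,
it follows that
\[\big|h_n-\log_p(R_n/|D(\mu)|)\big|\le2\ \text{ if }D(\mu)\ne0,
\qquad h_n\ge2\log_pR_n-O(1)\ \text{ otherwise}.\]
Taking $\mu=[a]-[b]$, we see that $\log(R_n'/R_n)$ is bounded. So there is a
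constant $C$ such that, for all $\mu$,
\begin{equation}\label{additive}
C^{-1}|D(\mu)|\le|D'(\mu)|\le C|D(\mu)| .
\end{equation}

Let $\gamma_1,\dots,\gamma_k$ be nontrivial elements of $\Gamma$, with
multipliers $q_j\in K$ and $q_j'\in K'$ of absolute value less than $1$.
Replacing them by conjugates, we may assume that their fixed points are distinct
from each other and from $a$, $b$ and $\infty$. Fix exponents $e_j\geq0$, and
put $w=\gamma_1^{n+e_1}\cdots\gamma_k^{n+e_k}$. As $n\to\infty$,
\[w(a)-w(b)=(C_0+o(1))\prod_jq_j^{\,n+e_j},\]
where $C_0\ne0$ does not depend on the $e_j$. Apply \eqref{additive} to integral
combinations of the divisors $[w(a)]-[w(b)]$, and let $n\to\infty$. A single
monomial shows that $\prod|q_j|=\prod|q_j'|$. The general case then shows that
$|P(q)|$ and $|P(q')|$ agree up to a bounded factor, uniformly in
$P\in\Z[t_1,\dots,t_k]$. Replacing $P$ by its powers, we get $|P(q)|=|P(q')|$.

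As in \S\ref{torelli}, there is then a common algebraically closed extension in
which every $\gamma\in\Gamma$ has the same multiplier $q_\gamma$ for both
embeddings. The two adjoint representations have the same character
$q_\gamma+1+q_\gamma^{-1}$. They are irreducible, because $\Gamma$ is Zariski
dense in $\PGL_2$. They are therefore conjugate, by a matrix that normalizes the
adjoint image of $\PGL_2$. All automorphisms of $\PGL_2$ are inner, so the two
Schottky embeddings are conjugate. The conjugating homography gives the required
isomorphism.
\end{proof}

\end{document}
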